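\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{define}{Definition}[section]
\newenvironment{proof}{\noindent\textbf{Proof:} }{\hfill $\blacksquare$\medskip}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\One}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\begin{center}{\Large\bf
Crystalline order of hard discs\\ on stretched exponential scales.
}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
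\end{center}

\begin{abstract}
We study hard discs in the Euclidean plane at large activity $z$, with vacancies, dislocations and all other defects allowed. We prove that under every Gibbs measure a region of radius $\exp((\log z)^c)$ is, with overwhelming probability, filled by one perfect triangular crystal. In terms of the distance $\eps\asymp1/\log z$ from close packing, the density of defects is at most $\exp(-\eps^{-c})$, and positional and orientational order persist up to distance $\exp(\eps^{-c})$. The spectral gap of the Glauber dynamics is at most $\exp(-\eps^{-c})$. The main tool is a coercivity inequality which extracts elastic rigidity from hard constraints, although these are not convex. Whether orientational order extends to infinite distance remains open.
\end{abstract}

\section{Introduction}

Hard discs form the planar gas whose particles do nothing but exclude each other. Since the simulations of B.~Alder and T.~Wainwright \cite{AW}, see also \cite{BK}, this gas is believed to freeze. No phase transition has been proved for hard spheres in any Euclidean dimension, cf.\ \cite{BMP}, where one is found in the hyperbolic plane.

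On the fluid side there has been much progress. In \cite{KKO}, Yu.~Kondratiev, T.~Kuna and N.~Ohlerich used the ``second carr\'e du champ'' of D.~Bakry and M.~Emery \cite{BE} to obtain a criterion for a spectral gap of the Glauber dynamics. In \cite{G26}, A.~G\"obel, M.~Jenssen, M.~Michelen, M.~Pappik, W.~Perkins and L.~Schiller showed that this criterion implies uniqueness of the Gibbs measure and exponential decay of correlations. For discs of unit diameter it covers $\pi z<7.55$.

Little is known about the dense side. T.~Richthammer proved that all Gibbs measures are translation invariant \cite{R07} and bounded the displacements of the particles from below \cite{R16}. D.~Aristoff \cite{Ar} and A.~Magazinov \cite{Ma} proved percolation at large activity. Orientational order was obtained by A.~Ga\'al \cite{Ga} for discs which are required to form a deformed lattice, following the treatment of soft interactions with isolated defects in \cite{HMR}. For the unrestricted model, a comparison of areas bounds the density of defects by roughly $1/\log z$. This gives crystals of radius about $\sqrt{\log z}$. We know of no earlier bound beyond a power of $\log z$.

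Here we go beyond every power. Theorem~\ref{main} states that under any Gibbs measure, with probability at least $1-r^2\exp(-(\log z)^c)$, the particles in a disc of radius $r$ are matched with the sites of one rigid triangular lattice, each within distance $(\log z)^{-1+\kappa}$ of its site. Here $\kappa>0$ is arbitrary and $c>0$ depends on $\kappa$.

There are two difficulties. First, the rigidity of a hard disc crystal is entirely entropic. There is no harmonic approximation, even at close packing, where one finds the polytope model of \cite{SW}, a vector analogue of the hammock model of \cite{BLL}. At finite activity the constraints are not even convex. Second, cutting the plane into regions of size $r$ changes the free energy by order $r$ per region, whereas a dislocation costs only a multiple of $\log r$. Crystals of different topology must therefore be compared without surface errors.

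In Section~\ref{secstates} we introduce auxiliary systems in which each particle is confined to a cell, as in \cite{HR}. In Section~\ref{seccoer} we prove a coercivity inequality for them. It rests on the highest order term of the second carr\'e du champ, whose analogue is discarded in \cite{KKO}. This term forces a vector field to be locally almost constant, and a constant deformation is detected by the contacts between particles. In Section~\ref{secfree} we show that the cells are hardly ever felt, and we compute the free energy of a system with defects. In Section~\ref{secgibbs} we decompose an arbitrary configuration into crystalline regions and prove the theorem. We then deduce bounds on correlations, on jumps of the density and on the spectral gap.

We do not prove a phase transition. Our estimates lose powers of the logarithm of the length scale, and these losses have to be paid for by $\log z$.

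\section{States and dynamics}\label{secstates}

\subsection{Hard discs}

Let $\Gamma$ be the space of sets $\ga\subset\R^2$ whose points have mutual distance at least $1$. A probability measure $\mu$ on $\Gamma$ is a Gibbs measure with activity $z$ if, given the configuration outside a bounded set, the configuration inside is a Poisson process of intensity $z$ conditioned on the union being in $\Gamma$. Every such $\mu$ is translation invariant \cite{R07}. The Glauber dynamics \cite{KL,KKO} has the Dirichlet form
\[
\mathcal E(F,F)=\int_\Gamma\sum_{x\in\ga}|F(\ga\setminus x)-F(\ga)|^2\mu(d\ga).
\]
Its spectral gap is the infimum of $\mathcal E(F,F)/\Var_\mu F$.

Let $\La$ be the triangular lattice with unit spacing, and let $D(y,r)$ be the open Euclidean disc.

\begin{define}
A configuration $\ga$ is $(a,\delta)$-crystalline in $D$ if there is an isometric image $\La'$ of $a\La$ such that each point of $\ga\cap D$ is within $\delta$ of $\La'$, and each point of $\La'\cap D$ is within $\delta$ of $\ga$.
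\end{define}

\subsection{Notation}

The letters $c,C$ denote positive absolute constants. Our large parameter is $M$, and $\PP$ stands for a number $M^C$ whose exponent may change from line to line. We put
\[
L=\lceil\exp(M^\alpha)\rceil,\qquad \eps\asymp M^{-q}.
\]
The small constant $\alpha$ is fixed in Subsection~\ref{subper}. The large exponent $q$ is fixed last, and no other exponent depends on it. Finally $M\ge M_0(q)$. Thus $\sqrt\eps\,\PP$ and $(\eps L)^{-1}$ are small, while $\log L$ and $\log(1/\eps)$ are at most $M$.

We use the convex function $\Phi(t)=\sqrt{1+t^2}-1\asymp\min(t^2,|t|)$. For $s,t,\lambda\ge0$ and $0<\delta\le1$ it satisfies
\begin{equation}\label{young}
\begin{gathered}
\Phi(\lambda t)\le\max(\lambda,\lambda^2)\Phi(t),\qquad \delta t\le\Phi(t)+\delta^2,\\
\Phi'(s)t\le\delta\Phi(s)+4\delta^{-1}\Phi(t).
\end{gathered}
\end{equation}
By scaling, an inequality in terms of $\Phi$ which holds for all vector fields implies the same inequality with squares.

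Balls for the graph distance $d$ are denoted by $B(x,r)$. For $w:\La\to\R^2$ and an edge $e=(x,y)$ put $n_e=y-x$, $\Delta_ew=w_y-w_x$ and $w_e=n_e\cdot\Delta_ew$. A field $\rho(x)=b+\omega x^\perp$ is called rigid. It has $\rho_e=0$.

\begin{lem}\label{korn}
For $B=B(x,r)\subset\La$ and any $w$ there is a rigid $\rho$, with $|\rho|+r|\nabla\rho|\le Cr^{-2}\sum_B|w|$ on $B$, such that for $y\in B(x,r/2)$ and $e'\ni y$
\begin{gather*}
\sum_B|w-\rho|\le Cr\sum_{e\subset B}|w_e|,\qquad
|w_y-\rho_y|\le C\sum_{e\subset B}\frac{|w_e|}{1+d(y,e)},\\
|\Delta_{e'}(w-\rho)|\le C\sum_{e\subset B}\frac{|w_e|}{(1+d(y,e))^2}.
\end{gather*}
\end{lem}

\begin{proof}
Take the best rigid approximation in $\ell^1(B)$. The first bound is the Korn--Poincar\'e inequality $\inf_\rho\|w-\rho\|_{L^1}\le Cr\|\nabla w+\nabla w^T\|_{L^1}$, cf.\ \cite{Te}, for the piecewise affine interpolation. For the other two, apply it on dyadic balls around $y$ and sum the differences of successive rigid fields.
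\end{proof}

\subsection{Cell networks}

Let $a=(1-2\eps)^{-1/2}$. Particles at $a(x+\eps u_x)$, $x\in\La$, respect the hard core along $e$ exactly if the gap
\[
g_e(u)=1+u_e+\frac\eps2|\Delta_eu|^2
\]
is non-negative. We write $\bar g_e=1+u_e$ for its linear part.

We need this model on lattices with defects. Let $G$ be a finite graph of degree at most six, whose balls of radius $r\ge1$ have at most $Cr^2$ sites. Each edge $e=(x,y)$ carries a unit vector $n_e$ and a rotation $O_e$, and now $\Delta_eu=O_eu_y-u_x$. We identify data which differ by reversing edges or by changing bases at the sites. Put $V(g)=e^M\max(-g,0)^3$ and
\begin{align*}
H(u)&=\sum_ec_eV(g_e)+U(u),\\
U(u)&=\sum_x\Big[\frac{|u_x|^2}{\ell_x^2}+\frac{(|u_x|-M/2)_+^3}{M^2}\Big]
+\theta\!\!\sum_{0<d(x,y)\le2R}\!\!c_{xy}\Big(|u_x|^2+|u_y|^2-\frac{M^2}8\Big)_+^3 .
\end{align*}
The three parts of the convex function $U$ are called the mass, site and pair terms. The numbers $R=\PP$ and $\theta=1/\PP$ are fixed in Subsection~\ref{subcoer}, with $\theta R^2M^6\le1$. The coefficients $c_e,c_{xy}\in[0,1]$ equal $1$ except during interpolations. A ball is flat if it is isomorphic to a ball of $\La$ and all coefficients in it equal $1$.

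\begin{define}
These data form a network if $\ell:G\to[1,L]$ is $1$-Lipschitz and each ball $B(x,\ell_x-1)$ is flat. Its measure is $\nu=Z^{-1}e^{-H}du$ on $\Omega=\{u:|u_x|\le M\text{ for all }x\}$.
\end{define}

We write $\E$ for the expectation, and $\nu_B$, $\E_B$ for conditioning on $u$ outside $B$. The contact force is $\tau_e=-c_eV'(g_e)$. It satisfies $0\le\tau_e\le Mc_eV''(g_e)$. Let $\lambda_x$ be the surface measure on $\{|u_x|=M\}$ with density $e^{-H}/Z$. For a vector field $S$, integration by parts reads
\begin{equation}\label{ibp}
\E[\dv S-S\cdot\nabla H]=\sum_x\lambda_x[S_x\cdot u_x/M].
\end{equation}

We also use \emph{linear models}. They live on a torus, or on a ball of $\La$ with fixed values $|u_y|\le M$ outside. They have gaps $\bar g_e-\sqrt\eps$, cells of radius $M-2\sqrt\eps$, no pair term, and a constant $\ell\in[1,\infty]$. Their Hamiltonians are convex.

\section{Coercivity inequality for cell networks}\label{seccoer}

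\subsection{Contact forces}

The purpose of the cells is to bound the forces for all boundary conditions. Put $m=\lceil M^3\rceil$.

\begin{lem}\label{force}
Let $B=B(x,m)$, $e\ni x$, $\psi\ge0$ and $\eps\le\delta\le1/10$. Given any values outside $B$,
\[
\E_B[\tau_e\psi]+\lambda_x[\psi]+\delta^{-1}\E_B\big[(\One_{|g_e|\le\delta}+\One_{|u_x|\ge M-\delta})\psi\big]\le\PP\,\E_B[\psi+|\nabla_B\psi|],
\]
where $\lambda_x$ is also conditioned. If $c_e=1$, then $|g_e|\le\delta$ may be replaced by $g_e\le\delta$. The same holds for linear models if $B$ contains no fixed site. The constant does not depend on $R$.
\end{lem}

\begin{proof}
Let $\zeta_y=e^{-d(x,y)/(10M)}\One_B(y)$ and $S_y=-\zeta_yu_y$. If $e'=(y,y')\subset B$ and $g_{e'}\le1/10$, then
\[
S\cdot\nabla g_{e'}\ge\zeta_y(1-g_{e'}-o(1))-(1+o(1))M|\zeta_y-\zeta_{y'}|\ge\zeta_y/2.
\]
On edges leaving $B$ we have $\tau_{e'}|S\cdot\nabla g_{e'}|\le\PP e^{M-M^2/10}\le1$. Apply \eqref{ibp} to $\psi\chi S$, where $\chi$ is $1$, or the truncation to $[0,1]$ of $(g_e+\delta)/(2\delta)$ or of $(M-|u_x|)/\delta$. The force terms inside $B$, the term $\psi S\cdot\nabla\chi$ and the surface terms all enter with the same sign. The remaining terms are bounded by the right hand side. Finally, if $c_e=1$ then $\tau_e\ge1/\delta$ on $\{g_e<-\delta\}$.
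\end{proof}

Next we show that a circuit of loaded triangles controls the strain inside it. Let $B=B(x,r)$, with $B(x,r+1)$ flat, and fix the values outside $B$. Let $r\le K\le\PP$. Assume that some $u^*\in\Omega$ with these values has $\bar g_e\ge1/K$ on all edges meeting $B$, and that $|\nabla_BU|\le K$. Let $\pi$ be $\nu_B$ conditioned on $|u-u^*|\le K$. Call $e$ \emph{weak} if $\pi[\tau_e]<1/K$. For a vector field $v$, let $D_Bv$ be the block of its Jacobian with both indices in $B$.

\begin{lem}\label{circuit}
Let $w$ be the coordinatewise median of $v_B$ under $\pi$. Then
\begin{equation}\label{poinc}
\pi\Big[\Big(1+\sum_{e\cap B\ne\emptyset}\tau_e\Big)\Phi(|v_B-w|)\Big]\le K^C\pi[\Phi(|D_Bv|)].
\end{equation}
Assume in addition:
\begin{enumerate}
\item[(a)] there is a circuit around $x$ in $B(x,r-1)$ such that no triangle touching it has a weak edge;
\item[(b)] the sum of $\pi[|\nabla_BU|]$ and the surface measure of the boundary of the support of $\pi$ is at most $1/(4K)$.
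\end{enumerate}
Then for $e_0\ni x$
\begin{equation}\label{circ}
\pi[\Phi(v_{e_0})]\le K^C\pi\Big[\Phi(|D_Bv|)+\sum_{e\subset B}\tau_e\Phi(v_e)\Big].
\end{equation}
\end{lem}

\begin{proof}
The proof of Lemma~\ref{force}, with $S=u^*-u$, gives
\begin{equation}\label{layer}
\pi[\tau_e\psi]+\delta^{-1}\pi[\One_{g_e\le\delta}\psi]\le K^C\pi[\psi+|\nabla\psi|],\qquad \eps\le\delta\le1/(4K).
\end{equation}
Taking $\delta=\sqrt\eps$, we see that the complement of the convex set $\{\bar g_e\ge0\text{ for all }e\}$ contributes at most $\sqrt\eps K^C\pi[\psi+|\nabla\psi|]$ to $\pi[\psi]$. On that set $\pi$ is log-concave. A log-concave probability measure whose support has diameter at most $2K$ has Cheeger constant at least $1/K$, cf.\ \cite{LS}. Hence $\pi[(1+\sum\tau_e)\psi]\le K^C\pi[|\nabla\psi|]$ whenever $\psi\ge0$ vanishes on a set of measure $1/2$. Apply this to $\Phi$ of the positive and negative parts of the coordinates of $v_B-w$, and use \eqref{young}. This proves \eqref{poinc}.

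By \eqref{poinc} and Jensen's inequality, \eqref{circ} follows if $|w_{e_0}|\le K^C\Sigma$, where $\Sigma=\sum_{e\subset B}\pi[\tau_e]|w_e|$. The triangles in (a) are connected through edges. Passing from one to the next, we find a rigid $\rho$ with $|w-\rho|\le K^C\Sigma$ on the circuit. Let $\tilde w=w-\rho$ on and inside the circuit, and $\tilde w=0$ outside. Then $\sum\pi[\tau_e]|\tilde w_e|\le K^C\Sigma$. Integration by parts for the field $\langle\tilde w,u-u^*\rangle\tilde w$ gives
\[
|\tilde w|^2\le K|\tilde w|\Big(\sum_e\pi[\tau_e]\big(|\tilde w_e|+4\eps M|\tilde w|\big)+\frac{|\tilde w|}{4K}\Big).
\]
Thus $|\tilde w|\le K^C\Sigma$, and $w_{e_0}=\tilde w_{e_0}$.
\end{proof}

\subsection{Second carr\'e du champ and decay of correlations}

As in \cite{HS}, we associate a vector field to each bounded function $F$. Solve $-\Delta\varphi+\nabla H\cdot\nabla\varphi=F-\E F$ on $\Omega$ with Neumann conditions, and put $v=\nabla\varphi$. Then $\Cov(f,F)=\E[\nabla f\cdot v]$. Since $\Omega$ is convex, $v\in H^1$ and the boundary term in the integrated Bochner formula is non-negative, cf.\ \cite[Chapter~3]{Gr}. So $\Var F\ge\E[|Dv|^2+\nabla^2H[v,v]]$, with the Hilbert--Schmidt norm. This means
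\begin{equation}\label{bochner}
\Var F\ge\mathcal B(v)-\eps\sum_e\E[\tau_e|\Delta_ev|^2],
\end{equation}
where
\[
\mathcal B(v)=\E\Big[|Dv|^2+\sum_ec_eV''(g_e)(\nabla g_e\cdot v)^2+\nabla^2U[v,v]\Big].
\]
We call a model \emph{stable} if $\mathcal B(v)\le2\Var F$ for all $F$. Linear models are stable, as the negative term is absent.

\begin{lem}\label{decay}
Consider a stable model with $\ell\le\bar\ell$ on a ball $B(x,r)$ without fixed sites, where $r\ge\PP\bar\ell$. If $f$ depends on $B(x,r/2)$ and $h$ on the complement of $B(x,r)$, then
\[
|\Cov(f,h)|\le e^{-M^2}\|f\|_\infty\|h\|_\infty.
\]
For linear models the constant $\PP$ does not depend on $R$.
\end{lem}

\begin{proof}
Let $\E_y=\E_{B(y,m+1)}$ and $F_y=\E_yF$. Norms are in $L^2(\nu)$. We first show that if $F$ depends on $B(x,2r/3)$, then
\begin{equation}\label{block}
\Var F\le\PP\bar\ell^2\sum_y\|F-F_y\|^2 .
\end{equation}
Put $\delta_y=-\dv_yv_y+\nabla_yH\cdot v_y$. Then $\E[F_y\delta_y]=0$, so $\Var F=\sum_y\E[(F-F_y)\delta_y]$. Only $y\in B(x,3r/4)$ contribute. The terms containing the force of $e=(y,y')$ add up to
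\[
-\E\big[(F-F_y)\,\tau_e\nabla g_e\cdot v\big]-\E\big[(F_y-F_{y'})\,\tau_e\nabla_{y'}g_e\cdot v_{y'}\big].
\]
For the first one let $\eta=\nabla g_e\cdot v$. Lemma~\ref{force} with $\psi=\tau_e\eta^2$, followed by the Cauchy--Schwarz inequality, gives $\|\tau_e\eta\|^2\le\PP\,\E[c_eV''\eta^2+|\nabla\eta|^2]$. In the second one, $F_y-F_{y'}$ does not depend on $B(y,m)$, so Lemma~\ref{force} applies with $\psi=|v_{y'}|$. The mass term bounds the sum of $\|v_y\|^2$ over $B(x,r)$ by $\bar\ell^2\mathcal B(v)$. Altogether $\Var F\le\PP\bar\ell\,(\sum\|F-F_y\|^2)^{1/2}\mathcal B(v)^{1/2}$, which proves \eqref{block}.

We now adapt the Chebyshev argument of D.~Gosset and Y.~Huang \cite{GH}. Split the projections $\E_y$, $y\in B(x,3r/4)$, into $\PP$ families of non-interacting ones, and let $\Pi$ be their product, taken family by family. Both $\Pi$ and $\Pi^*$ fix $h$, and both enlarge the domain of dependence of a function by at most $\PP$. Each projection commutes with all but $\PP$ others. The detectability lemma of \cite{AAV} states that in this situation
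\[
\sum_y\|(1-\E_y)\Pi F\|^2\le\PP(\|F\|^2-\|\Pi F\|^2).
\]
Centre $f$, and let $\mathcal V$ be the span of $(\Pi^*\Pi)^jf$ for $j\le k=\lfloor r/\PP\rfloor$. For $F\in\mathcal V$, \eqref{block} applies to $\Pi F$. Hence the compression of $\Pi^*\Pi$ to $\mathcal V$ has spectrum in $[0,1-\beta]$, with $\beta=1/(\PP\bar\ell^2)$. A rescaled Chebyshev polynomial $T_k$ of degree $k$ has $T_k(1)=1$ and $|T_k|\le2e^{-k\sqrt\beta}$ on this interval. The claim follows from $\langle h,f\rangle=\langle h,T_k(\Pi^*\Pi)f\rangle$.
\end{proof}

We use this as follows. Let $H_s$, $0\le s\le1$, satisfy the assumptions of the lemma. Suppose that $\partial_sH_s$ depends on the complement of $B(x,r)$ and is bounded by $e^{2M}$. Since $\partial_s\E f=-\Cov(f,\partial_sH_s)$, the law on $B(x,r/2)$ changes by at most $e^{2M-M^2}$ in total variation.

\subsection{Coercivity inequality}\label{subcoer}

A line of unloaded edges would allow the crystal to slip. The next lemma excludes such lines for every boundary condition.

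\begin{lem}\label{noslip}
There is $R=\PP\ge3m$ with the following property. In the linear model on $B(0,R)$ with $\ell=\infty$ and any boundary values, there is a lattice sphere around $0$, of radius between $2$ and $R/5$, such that all edges of the triangles touching it have $\E\tau_e\ge c/M$.
\end{lem}

\begin{proof}
For $e=(x,y)$, consider the factor by which $\int e^{-H}du_x$, with $\ell=\infty$, grows when the term of $e$ is deleted. Let $j_e$ be the minimum of $1$ and the logarithm of this factor.

First take the linear model on $\La/4R\La$, with any $\ell$. The law of $u_x$ is even and log-concave, so $|u_x|\le M-200$ with probability $1-O(1/M)$. We have $\E\bar g_e=1$. By Markov's inequality and Lemma~\ref{force}, with probability at least $1/2$ the six gaps at $x$ also lie in $[1/\PP,40]$. Given its neighbours, $u_x$ is then confined, up to negligible weight, to a convex polygon of bounded diameter whose sides have the six lattice normals. On this polygon $U$ varies by at most $C$. Deleting the longest side adds at least the equilateral triangle over it, so some $j_e$ is at least $c$. By symmetry $\E j_e\ge c$ for all $e$.

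Now let $\ell=R/\PP_1$, where $\PP_1$ is twice the constant of Lemma~\ref{decay}. Switch off the edges leaving $B(0,R)$, both on the torus and in the model with boundary values. The two results agree inside. Hence $\E j_e\ge c$ holds for the edges of $B(0,R/5+2)$ in the model with boundary values and this $\ell$.

Return to $\ell=\infty$, and let $\mathcal C$ be a set of such edges at mutual distance at least $2$. The total mass term is at most $CM^2R^2/\ell^2=CM^2\PP_1^2$. By Jensen's inequality for the massive measure, deleting the edges of $\mathcal C$ raises $\log Z$ by at least
\[
\log\E\exp\sum_{\mathcal C}j_e\ge c|\mathcal C|-CM^2\PP_1^2 .
\]
Deleting an edge is the same as adding $3M$ to its gap. By Pr\'ekopa's theorem \cite{Pr}, $\log Z$ is concave in such shifts, so the increase is at most $3M\sum_{\mathcal C}\E\tau_e$. Therefore at most $CM^2\PP_1^2$ edges of $B(0,R/5+2)$ have $\E\tau_e<c/(6M)$. This number does not depend on $R$, and we take $R$ much larger.
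\end{proof}

We abbreviate $D_xv=D_{B(x,2R)}v$. Let $W_x$ be the event that $|u_y|\ge M/2$ for some $y\in B(x,R)$.

\begin{theorem}\label{coer}
One can choose $\theta=1/\PP$ and $\ell_0=\PP$ such that the following holds for all networks and all vector fields $v$. If $\ell_x\ge\ell_0$, $B=B(x,R)$ and $e_0\ni x$, then
\begin{equation}\label{coerloc}
\E\Phi(v_{e_0})\le\PP\,\E\Big[\Phi(|D_xv|)+\sum_{e\subset B}\tau_e\Phi(v_e)+\One_{W_x}\Phi(|v_B|)\Big].
\end{equation}
Moreover,
\begin{multline}\label{coerglob}
\sum_e\E[(1+\tau_e)\Phi(|\Delta_ev|)]\le\PP\,\E\Big[\sum_x\Phi(|D_xv|)+\sum_e\tau_e\Phi(v_e)\\
+\sum_x\frac{|v_x|^2}{\ell_x^2}+\sum_{\ell_x\ge\ell_0}\One_{W_x}\Phi(|v_{B(x,R)}|)\Big].
\end{multline}
\end{theorem}

\begin{proof}
Let $\mathcal N$ be the event that $\bar g_e<1/K$ for an edge meeting $B$, or $|u_y|>M-1/K$ for a site of $B$. By Lemma~\ref{force} we can fix $K=\PP\ge CMR$ such that $\E[\One_{\mathcal N}\psi]\le\frac14\E[\psi+|\nabla_{B(x,2R)}\psi|]$. Take $\psi=\Phi(v_{e_0})$ and use \eqref{young}. It then suffices to prove \eqref{coerloc} for $\pi=\nu_B$, with boundary values admitting some $u^*\notin\mathcal N$.

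We check the assumptions of Lemma~\ref{circuit}; the conditioning there is void for this $K$. Choose $\ell_0$ and $1/\theta$ so large that the mass and pair terms contribute at most $1/(100K)$ to $|\nabla_BU|$. Since $u^*$ stays away from the cell boundaries, \eqref{layer} also holds for the surface measures and for the layers $\{|u_y|\ge M-\delta\}$.

Let a tilde refer to the linear model with $\ell=\infty$ and the same boundary values. By \eqref{layer}, with $\pi$-probability at least $1/2$ all $\bar g_e\ge\sqrt\eps$ and all $|u_y|\le M-2\sqrt\eps$. Hence $\tilde Z\ge cZ$ for the normalizations on $B$. Also $\tilde Z\ge e^{-\PP}$, so configurations with some $\bar g_e<0.9\sqrt\eps$ are negligible in the linear model. In any other configuration, and for a given $e=(y,y')$, move $u_y$ along $n_e$ until $g_e$ equals the former value of $\bar g_e-\sqrt\eps$. The displacement is $(1+o(1))\sqrt\eps$, the map is injective with Jacobian $1+o(1)$, and all other gaps are positive afterwards. Therefore $\pi[\tau_e]\ge c\tilde\E\tau_e-o(1/M)$, and Lemma~\ref{noslip} gives (a).

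The site terms and the surface measures contribute at most $\PP\pi(W_x)$ to (b). So either (b) holds and \eqref{circ} applies, or $\pi(W_x)\ge1/\PP$. In the second case \eqref{poinc} gives $\Phi(|w|)\le\PP\pi[\One_{W_x}\Phi(|v_B|)+\Phi(|D_Bv|)]$, and then the same bound for $\pi[\Phi(v_{e_0})]$. This proves \eqref{coerloc}.

For \eqref{coerglob}, remove the factor $\tau_e$ on the left by Lemma~\ref{force}. If $e\ni x$ and $\ell_x\le2\ell_0$, use the mass term. Otherwise apply the last bound of Lemma~\ref{korn} on $B(x,\ell_x/2)$, then Jensen's inequality and \eqref{coerloc}. The kernel in that bound has sum at most $C\log L$.
\end{proof}

\begin{corollary}\label{stable}
Every network is stable, and the field associated to $F$ satisfies
\begin{equation}\label{gradv}
\sum_e\E[(1+\tau_e)|\Delta_ev|^2]\le\PP\Var F.
\end{equation}
Furthermore, there is $\PP_0$ with the following property. If two networks agree on $B(x,\PP_0\ell_x)$, and $\ell\le2\ell_x$ there, then their laws on $B(x,\ell_x+2R)$ differ by at most $e^{-M^2/2}$.
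\end{corollary}

\begin{proof}
We have $v_e=\nabla g_e\cdot v+O(\eps M|\Delta_ev|)$. If $\ell_x\ge\ell_0$, then on $W_x$ the Hessian of the pair terms in $B(x,R)$ is at least $\theta|v_{B(x,R)}|^2$. So the quadratic version of \eqref{coerglob} bounds the left side of \eqref{gradv} by $\PP\mathcal B(v)$. Insert this in \eqref{bochner}.

For the last statement let $\Sigma$ be the lattice sphere of radius $\lfloor\PP_0\ell_x/2\rfloor$ around $x$. In both networks, interpolate $\ell$ linearly to $\min(\ell,\max(1,d(\cdot,\Sigma)))$. Then switch off all terms joining the exterior of $\Sigma$ to the rest. All intermediate models are networks, and the final ones agree inside $\Sigma$. Lemma~\ref{decay} applies along the way.
\end{proof}

\subsection{Transport inequality}

We also need a non-linear form of \eqref{bochner}. We obtain it by the transport method of \cite{CE}, keeping the remainder as in \cite{Kl}. Let $\nu'=e^{-H'}du/Z'$ be a probability measure on a bounded set, with $H'$ bounded. There is a gradient $T$ of a convex function which maps $\nu$ to $\nu'$ and satisfies the Jacobian equation almost everywhere, cf.\ \cite{Mc}. Put $v(u)=T(u)-u$. Then
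\[
\log(Z'/Z)=\E[H-H'\circ T+\log\det(1+Dv)].
\]

The field $v$ has bounded variation, and the singular part of $Dv$ is positive semi-definite. We include its mass in $\E\Phi(|D_xv|)$. With this convention Theorem~\ref{coer} extends to $v$ by dilation and mollification. We have $t-\log(1+t)\ge c\Phi(t)$. The trace of a convex function of a symmetric matrix decreases on passing to diagonal blocks, and the balls $B(x,2R)$ split into $\PP$ disjoint families. So \eqref{ibp} gives
\begin{equation}\label{transport}
\log\frac{Z'}Z\le\E[H+\nabla H\cdot v-H'\circ T]+\sum_x\lambda_x\Big[\frac{v_x\cdot u_x}M\Big]-\frac1\PP\sum_x\E\Phi(|D_xv|).
\end{equation}
From now on all coefficients equal $1$ unless stated otherwise. If $g'_e=g_e+\nabla g_e\cdot v+\beta_e$, the form of $V$ and the bound $|g_e|\le3M$ give
\begin{equation}\label{edge}
V(g_e)+V'(g_e)\nabla g_e\cdot v-V(g'_e)\le\tau_e\beta_e-\frac cM\tau_e\Phi(g'_e-g_e).
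\end{equation}

\begin{corollary}\label{tangent}
Let $Z(b)$ be the normalization with gaps $g_e+b_e$, where $|b_e|\le3M$. Then
\[
\log(Z(b)/Z)\le\sum_e\big(b_e\E\tau_e+\sqrt\eps|b_e|\big).
\]
\end{corollary}

\begin{proof}
Here $\beta_e=b_e+\frac\eps2|\Delta_ev|^2$, and the surface terms in \eqref{transport} are non-positive. The quantity $U(u+v)-U(u)-\nabla U\cdot v$ bounds the last two sums in \eqref{coerglob}, up to a factor $\PP$. Furthermore
\[
\Phi(v_e)\le C\Phi(g'_e-g_e)+C|b_e|+\eps\PP\Phi(|\Delta_ev|),\qquad|\Delta_ev|^2\le CM\Phi(|\Delta_ev|).
\]
By \eqref{coerglob}, the negative terms absorb $\frac\eps2\sum\E\tau_e|\Delta_ev|^2$ up to $\eps\PP\sum|b_e|$.
\end{proof}

\section{Free energy of cell networks}\label{secfree}

\subsection{Periodic networks}\label{subper}

Let $\nu_\ell$ be the measure of the network on $\T_0=\La/L^3\La$ with constant $\ell$. Define $f$ and $p(\ell)$ by
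\[
f=L^{-6}\log Z\quad\text{for }\ell=L,\qquad\nu_\ell[\tau_e(n_e+\eps\Delta_eu)]=p(\ell)n_e,
\]
and put $p=p(L)$. The second expectation is parallel to $n_e$ by symmetry.

The constants in Theorem~\ref{coer} are too large to show that $u$ stays well inside its cell. We need better constants, but only for typical configurations.

\begin{prop}\label{loc}
We have $|f|\le C$ and $c\le p\le C$. If $\alpha$ is small enough, then $\nu_\ell(|u_0|\ge M/30)\le L^{-20}$ for all $\ell\in[1,L]$.
\end{prop}

\begin{proof}
Let $X$ be a coordinate of $u_0$. It suffices to prove, for $1$-Lipschitz $\phi$ and $F=\phi(X)$, that
\begin{equation}\label{key}
\Var F\le M^{1.6}\,\E\phi'(X)^2+L^{-30}.
\end{equation}
Indeed, $X$ has median zero. Taking for $\phi$ a ramp of width $10M^{0.8}$ gives
\[
\nu_\ell(X\ge s+10M^{0.8})\le\tfrac1{50}\nu_\ell(X\ge s)+L^{-30},\qquad s\ge0,
\]
which we iterate. Let $v$ be associated to $F$, so that $\Var F\le\E[|\phi'||v_0|]$. For $\ell\le M^{0.7}$, \eqref{key} follows from the mass term in $\mathcal B$. So let $\ell>M^{0.7}$. Then $|\nabla_xU|\le C$.

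\emph{Step 1: the mean force.} Formula \eqref{ibp} with $S=u$ gives $\E\tau_e\le C$. Next, $e^{-V(g_e)}\le Ce^{\bar g_e-|\bar g_e|}$ and $\sum_e\bar g_e=3L^6$. Integrating along the lattice lines of two directions, we get $\log Z\le CL^6$. Restricting to $|u_x|\le1/2$ gives $\log Z\ge-CL^6$. In the same way, for a constant shift $b_e=b$ we get $\log Z(b)\ge(2\log b-C)L^6$. With a large constant $b$, Corollary~\ref{tangent} now gives $\E\tau_e\ge c$. This proves the bounds on $f$ and $p$.

\emph{Step 2: large and small gaps.} Corollary~\ref{tangent} with negative shifts gives $\nu_\ell(g_e\ge b_e,\ e\in\mathcal C)\le\exp(-c\sum_{\mathcal C}b_e)$ for any edge set $\mathcal C$ and any $b_e\ge0$. By integration,
\begin{equation}\label{large}
\E\exp\sum_es_e(g_e)_+\le\exp\Big(C\sum_es_e\Big),\qquad0\le s_e\le c.
\end{equation}
If the edges of $\mathcal C$ have mutual distance at least $2$, then
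\begin{equation}\label{small}
\nu_\ell(\bar g_e\le\delta,\ e\in\mathcal C)\le(C\delta)^{|\mathcal C|},\qquad\delta\ge\sqrt\eps.
\end{equation}
To see this, choose an endpoint $x$ of each edge and add $3$ to the six gaps at $x$. This multiplies $Z$ by at most $C^{|\mathcal C|}$. After the shift, $u_x$ can be moved by a unit distance within its cell without exceeding any original edge term. Before the shift, the event confines $u_x$ to a strip of width $C\delta$, up to negligible weight. Averaging over these moves gives \eqref{small}.

Let $k$ be a large constant. Call $y$ \emph{regular} if the edges meeting $B(y,k)$ satisfy:
\begin{enumerate}
\item[(R1)] $k^{-10}\le\bar g_e\le k$;
\item[(R2)] $\sum\min(\bar g_e,1)\ge c_0n$ along each self-avoiding path of $n\ge\sqrt k/2$ edges;
\item[(R3)] $\sum_{e\subset B(y,j)}|u_e|/(1+d(y',e))\le C_0j$ for $\sqrt k\le j\le k$ and $y'\in B(y,j)$.
\end{enumerate}
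On a path violating (R2), half of the gaps are at most $2c_0$. For small $c_0$ and large $C_0$, union bounds based on \eqref{large} and \eqref{small} show that $n$ sites at mutual distance more than $3k$ are all irregular with probability at most $(Ck^{-4})^n$. Here one uses that at least half of them fail by small gaps, or at least half by large gaps. Fix $k$ large. By a Peierls argument, with probability $1-Ce^{-cr}$ there is a circuit around $x$ in $B(x,r/2)$ whose sites, and their neighbours, are regular.

\emph{Step 3: an edge $e$ at a regular site $y$ can be closed.} We claim that some $w$ supported in $B(y,k)$ has $\bar g_e+w_e<0$, and $\bar g_{e'}+w_{e'}\ge0$ for all other edges meeting $B(y,k)$. We use the duality between motions and stresses, cf.\ \cite{Co}. If the claim fails, Farkas' lemma gives $\sigma_{e'}\ge0$, $e'\ne e$, with
\begin{equation}\label{farkas}
\sum\sigma_{e'}(\bar g_{e'}+w_{e'})\le\bar g_e+w_e\qquad\text{for all such }w.
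\end{equation}
Thus the stress $\sigma$ is in equilibrium at the sites of $B(y,k)$ not on $e$. Fix a lattice direction $n$ and orient all edges so that $n_{e'}\cdot n\ge1/2$. Then $\sigma_{e'}n_{e'}\cdot n$ is an acyclic flow. It is a positive combination of paths which end on $e$ or outside $B(y,k)$. Let $\mathcal R$ be the set of edges at distance between $\sqrt k-1$ and $k/2$ from $y$. The paths meeting $\mathcal R$ are long, so (R2) gives $\sum\sigma\min(\bar g,1)\ge\frac{c_0}2\sum_{\mathcal R}\sigma$.

Let $w^0$ move each endpoint of $e$ by $0.6$ towards the other. Then $w^0_e=-1.2$, and $w^0_{e'}\ge-0.3$ otherwise. For each power of two $j\in[\sqrt k,k/4]$, Lemma~\ref{korn} and (R3) give a rigid $\rho_j$ with $|u-\rho_j|\le Cj$ on $B(y,2j)$. Let $\chi_j$ decrease linearly from $1$ at distance $j$ to $0$ at distance $2j$. Let $w$ be the average over $j$ of $w^0-\chi_j(u-\rho_j)$. Then $\bar g_e+w_e=-0.2$, while
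\[
\bar g_{e'}+w_{e'}\ge\tfrac12\min(\bar g_{e'},1)-\frac C{\log k}\One_{\mathcal R}(e').
\]
For large $k$ this contradicts \eqref{farkas}.

Shrinking $w$ slightly makes all inequalities strict. By compactness of the set of gaps allowed by (R1)--(R3), the margins and $|w|$ are controlled by constants. We integrate over a thin tube around the segment from $u$ to $u+w$ and obtain
\begin{equation}\label{close}
\E_{B(y,k)}\tau_e\ge c\qquad\text{if $y$ is regular and }|u|\le0.6M\text{ on }B(y,k).
\end{equation}

\emph{Step 4: good boundary values.} Let $r=\lceil M^{2\alpha}\rceil$, $K=r^4$ and $B=B(x,r)$. Let $\mathcal A$ be the event that the circuit of Step~2 exists, that (R2) holds for all paths of at least $r/8$ edges meeting $B$, and that $-\sqrt\eps\le\bar g_e\le r$ within distance $2M$ of $x$. Its probability is at least $1-L^{-100}$. Call the values outside $B$ good if $\nu_B(\mathcal A)\ge1/2$. Fix such values and some $u^0\in\mathcal A$ which has them.

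There is $u^*$ with the same boundary values and $\bar g_e\ge c_0/5$ on all edges meeting $B$. By linear programming duality, it suffices to show $\sum\sigma_e\bar g_e(u^0)\ge c_0/5$ for each stress $\sigma\ge0$ of total mass one in equilibrium on $B$. Testing equilibrium with the field $(x-y)\One_B(y)$ shows that the edges leaving $B$ carry mass at most $2/r$. So the paths of the associated flow have total weight at most $2/r$. The flow summed over all edges is at least $1/2$, and paths shorter than $r/8$ account for at most $1/4$. The bound follows from (R2).

The sum of $\bar g_e$ along a lattice line through $B$ is fixed by the boundary values, and is at most $Cr^2$. So all configurations with $\bar g_e\ge-1$ on the edges meeting $B$ are within $Cr^3$ of $u^0$. The other configurations have weight at most $\exp(-e^M/2)$, which is negligible. By Lemma~\ref{korn} on $B(x,M)$ we have $|\Delta_eu^0|\le Cr\log M$ on $B$. Hence $|u-u^*|\le K$ implies $|u_y-u_x^0|\le2K$ for all $y\in B$.

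Suppose first that $|u^0_x|>M/2+M^{0.8}$. Then the site terms in $B$ have Hessian at least $cM^{-1.4}$ on this set. Otherwise the set lies inside the cells, and $|\nabla_BU|\le CrM^{-0.4}$ on it. For small $\alpha$ this is (b) of Lemma~\ref{circuit}. By \eqref{close}, an endpoint of a weak edge in $B(x,r/2+1)$ is regular with probability at most $C/K$. So in some configuration of $\mathcal A$ no such endpoint is regular, and its circuit satisfies (a).

\emph{Step 5.} Let $\mathcal G_x$ be the event that the boundary values are good and $\bar g_e\ge-1$ on all edges meeting $B$. It has probability at least $1-3L^{-100}$. The two cases of Step~4, with \eqref{circ} and \eqref{gradv}, give for small $\alpha$
\[
\sum_x\sum_{e\ni x}\E[\One_{\mathcal G_x}v_e^2]\le(CM^{1.4}+K^CM)\Var F\le M^{1.5}\Var F.
\]
By Lemma~\ref{korn} on $B(0,\ell)$,
\[
|v_0|\le C\sum_e\frac{|v_e|}{1+d(0,e)}+\frac C{\ell^2}\sum_y|v_y|.
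\]
The second sum, together with the part of the first sum on the events $\mathcal G_x$, has second moment at most $CM^{1.5}\log L\,\Var F$. By \eqref{gradv}, the rest has expectation at most $L^{-40}(\Var F)^{1/2}$. This proves \eqref{key}.
\end{proof}

\subsection{Networks with defects}

Let $r:G\to[1,L]$ be $1$-Lipschitz, with all $B(x,r_x-1)$ flat. We make $G$ a network by putting $\ell_x=\max(1,r_x/Q)$, with $Q=\PP$ sufficiently large. Let $t_e=\E[\tau_e(n_e+\eps\Delta_eu)]$.

\begin{theorem}\label{free}
We have
\[
\big|\log Z-f|G|\big|\le\PP\sum_xr_x^{-2}.
\]
If $r_x\ge Q$, then
\[
\nu(|u_x|\ge M/30)+\lambda_x[1]\le L^{-19},\qquad\sum_{e\subset B(x,\ell_x)}|t_e-pn_e|^2\le\PP.
\]
\end{theorem}

\begin{proof}
Replace $\ell$ by $\min(\ell,s)$, $1\le s\le L$, both on $G$ and on the torus defining $f$. A site contributes $2s^{-3}\E|u_x|^2\One_{\ell_x>s}$ to $\partial_s\log Z$. If $\ell_x\ge2s$, the two contributions agree up to $e^{-M}$ by Corollary~\ref{stable}. The remaining values of $s$ contribute at most $CM^2/\ell_x^2$.

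At $s=1$, multiply all coefficients by $t\in[0,1]$. For $t=0$ the free energies per site agree. The contribution of a site to $t\partial_t\log Z$ is at most $\min(\PP,te^{2M})$ in modulus, by Lemma~\ref{force} and $V\le M|V'|$. Its integral against $dt/t$ is at most $\PP$. If $r_x\ge Q$, the integrals for $G$ and for the torus agree up to $e^{-M}$. This proves the first statement.

Let $r_x\ge Q$. The ball $B(x,2\PP_0\ell_x)$ is flat, and $|\ell_y/\ell_x-1|\le2\PP_0/Q$ on it. For large $Q$, its total mass term differs from the one with constant $\ell_x$ by at most $1$. Copy $\ell$ from $B(x,\PP_0\ell_x)$ to $\T_0$, and interpolate to the constant $\ell_x$ at twice that radius. By Corollary~\ref{stable} we may work with this network. Its measure is $\varrho\,\nu_{\ell_x}$ with $\varrho\le C$. Proposition~\ref{loc} and Lemma~\ref{force} give the bounds on $u_x$ and $\lambda_x$.

For the forces let $e\ni y$, $B=B(y,m)$ and $B^+=B(y,m+1)$, and fix $y_0\in B^+\setminus B$. Consider the weight $\prod e^{-V(g_{e'})}$ with the constraints $|u_{y'}-u_{y_0}|\le M/10$, $y'\in B^+$. Let $h_e$ be the conditional expectation of $\tau_e(n_e+\eps\Delta_eu)$ for this weight, given $u$ on $B^+\setminus B$. Put $h_e=0$ if these values violate the constraints. The proof of Lemma~\ref{force} gives $|h_e|\le\PP$. Adding a constant to $u$ does not change $h_e$.

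If $|u|\le M/20$ on $B(y,3R)\setminus B$, this weight differs from the constrained $\nu_B$ only by the mass term. By Proposition~\ref{loc}, and Lemma~\ref{force} with a cutoff as $\psi$, the failure of this condition or of the constraints contributes at most $\PP L^{-20}$ to the mean force. Hence
\[
t_e-p(\ell_x)n_e=\Cov_{\nu_{\ell_x}}(h_e,\varrho)+O(\PP/\ell_x).
\]
Let $v$ be associated to $\varrho$, and put $S=(v_{y'}-v_{y_0})_{y'\in B^+}$. For smooth $h$ with the invariance of $h_e$ we have $\Cov(h,\varrho)=\E[\nabla h\cdot S]$. By \eqref{ibp} and Lemma~\ref{force}, its modulus is at most $\PP\|h\|_\infty\E[|S|+|D_yv|]$. This extends to $h_e$ by mollification. Stability and \eqref{gradv} give $\sum_e|\Cov(h_e,\varrho)|^2\le\PP$.

This is the last claim with $p(\ell_x)$ in place of $p$. The same argument compares $\nu_{\ell'}$ with $\nu_\ell$ for $\ell\le\ell'\le(1+1/Q)\ell$, and gives $|p(\ell')-p(\ell)|\le\PP/\ell$. Summing, $|p(\ell)-p|\le\PP/\ell$.
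\end{proof}

\section{Crystalline order for Gibbs measures}\label{secgibbs}

\begin{theorem}\label{main}
For every $\kappa\in(0,1)$ there are $c>0$ and $z_0$ such that for each $z\ge z_0$ there is a spacing $a$, with $a-1\asymp1/\log z$, with the following property. For every hard disc Gibbs measure $\mu$ with activity $z$ and every $r\ge1$,
\[
\mu\big(\ga\text{ is not }(a,(\log z)^{-1+\kappa})\text{-crystalline in }D(0,r)\big)\le r^2\exp(-(\log z)^c).
\]
\end{theorem}

The proof takes up the next four subsections.

\subsection{Lattice spacing and pressure}

Put $M=(\log z)^{1/q}$. The quantities $f$ and $p$ are continuous in $\eps$. By Proposition~\ref{loc} we can choose $\eps\asymp1/\log z$ such that
\begin{equation}\label{tune}
\log z+2\log(a\eps)+f=\frac{3p}{2\eps}=\frac{\sqrt3}2a^2P_*,\qquad\text{where }P_*=\frac{\sqrt3\,p}{a^2\eps}.
\end{equation}
Let $\Xi$ be the grand canonical partition function on a large square torus $\T$. We claim that
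\begin{equation}\label{lower}
\log\Xi\ge(P_*-L^{-2})|\T|.
\end{equation}
Since $\E\tau_e\le C$, with $\nu_L$-probability at least $1/2$ all gaps exceed $-L^{-10}$. Multiplying $u$ by $1-2L^{-10}$ makes them non-negative. So the set of $u\in\Omega$ with non-negative gaps has volume at least $\frac14e^{fL^6}$. Each such $u$ is a packing of a rhombus with $L^6$ discs. Fill $\T$ with independent copies separated by corridors of width $2$. This loses a fraction $CL^{-3}$ of the area, and \eqref{tune} gives \eqref{lower}.

\subsection{Patterns}

We fix four numbers of the form $\PP$, in this order: $r_0=4Q\ell_0$, then $r_1\gg r_0$, then $J$, then $A$. Until $A$ is fixed, $\PP$ does not depend on it.

For a configuration $\ga$ on $\T$, let $\xi(y)$ be the supremum of all $r\le L$ such that $\ga$ is $(a,A\eps)$-crystalline in $D(y,r)$. The function $\xi$ is $1$-Lipschitz. By a measurable rule, extend $\ga$ to a saturated packing $\ga^+$ and take its Delaunay triangulation. An edge $e$ of it has the gap
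\[
g'_e=\frac{|e|^2-1}{2\eps a^2}\ge0.
\]
Among the levels $\xi_*=10^5r_1j$, $1\le j\le J$, choose one such that
\begin{equation}\label{pigeon}
\sum_{e\in\mathcal S}(g'_e-4M)_+\le\frac1J\sum_e(g'_e-4M)_+.
\end{equation}
Here the layer $\mathcal S$ consists of the edges whose midpoints satisfy $|\xi-\xi_*|<4\cdot10^4r_1$. This is possible because the layers are disjoint.

Put $r(y)=\max(1,(\xi(y)-\xi_*)/100)$. From a grid of mesh $1/100$, choose a maximal family $c_1,\dots,c_N$ with $|c_i-c_j|\ge\frac12\min(r(c_i),r(c_j))$. Let $\varsigma_i=\lceil r(c_i)\rceil$. The discs $D(c_i,\varsigma_i)$ cover $\T$, the discs $D_i=D(c_i,30\varsigma_i)$ have bounded overlap, and
\begin{equation}\label{count}
N\asymp\int_\T r(y)^{-2}dy,\qquad|\mathcal S|\le Cr_1^2N.
\end{equation}

Call $i$ \emph{inner} if $\xi(c_i)\ge\xi_*$. The particles in $D_i$ are then labelled by lattice sites. Choose the isometric image $\La_i$ of $a\La$ which minimizes the mean distance of the particles in $D(c_i,10\varsigma_i)$ from their sites. Round its position and angle to fixed grids, so that its points in $D_i$ move by at most $\eps$. Write the mean distance as $\eps d_i$. All particles in $D_i$ are within $CA\eps$ of $\La_i$.

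The \emph{pattern} of $\ga$ consists of $\xi_*$, the $c_i$ and $\varsigma_i$, the lattices $\La_i$ for inner $i$, and the positions of the particles in $D(c_i,3\varsigma_i)$ for $\varsigma_i\le r_1$, rounded to a grid of mesh $\eps$. These particles are called \emph{recorded}. Since $N\ge c|\T|/L^2$, there are at most $e^{\PP N}$ patterns with a given $N$.

A pattern determines a network as follows. Take the recorded positions and the points of $\La_i\cap D(c_i,3\varsigma_i)$, and identify points closer than $1/4$. The classes are the sites of $G$. They correspond bijectively to the particles $X_x$ of any $\ga$ with this pattern. Fix a point $y_x$ in each class, and let $i(x)$ be the index of the centre nearest to it. Join two sites if both indices are inner and their distance is at most $1.1$. These edges are Delaunay edges.

Let $\Theta_x$ be the rotation of $\La_{i(x)}$, or the identity if $i(x)$ is not inner. For $e=(x,x')$, let $O_e$ be the rotation by a multiple of $\pi/3$ nearest to $\Theta_x^{-1}\Theta_{x'}$, and let $n_e$ be the lattice direction nearest to $\Theta_x^{-1}(y_{x'}-y_x)$. Put
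\[
r_x=\max\Big(1,\tfrac1{10}\min_i(\varsigma_i+|y_x-c_i|)\Big)\asymp r(y_x).
\]
The balls $B(x,r_x-1)$ are flat and $\sum r_x^{-2}\le CN$, so Theorem~\ref{free} applies. Call an edge of $G$ \emph{deep} if $r_x\ge r_0$ at its endpoints. The edges of $G$ which are not deep, or which have a recorded endpoint, lie in $\mathcal S$.

Finally we define reference positions $Y_x$. For a recorded site, $Y_x$ is the recorded position. Otherwise $Y_x=\sum_i\chi_i(y_x)\La_i(x)$. Here $\La_i(x)$ is the point of $\La_i$ in the class $x$, and $\chi_i$ is a partition of unity subordinate to $D(c_i,2\varsigma_i)$ with $|\nabla\chi_i|\le C/\varsigma_i$. Write
\[
X_x=Y_x+a\eps\Theta_xu'_x,\qquad\Theta_x^{-1}(Y_{x'}-Y_x)=a(n_e+\eps s_e).
\]
Then $|u'_x|\le CA$, and $|u'_x|\le1$ at recorded sites. Neighbouring lattices differ by at most $C\eps(d_i+d_j)\le C\eps A$ on $D_i$. Hence $|s_e|\le\PP A/r_x$ on all edges. For unrecorded sites, and for edges between them,
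\begin{equation}\label{sbound}
\sum_x\frac{|u'_x|}{r_x^2}\le C\sum_{\varsigma_i>r_1}d_i,\qquad|s_e|\le C\sum_{\varsigma_i>r_1,\ e\subset D_i}\frac{d_i}{\varsigma_i}.
\end{equation}

\subsection{The weight of a pattern}

Fix a pattern, and let $\mathcal U$ be the set of all $u'$ which occur for it. Its contribution to $\Xi$ is $\mathcal W=z^{|G|}(a\eps)^{2|G|}|\mathcal U|$. Assume $\mathcal W>0$, and let $u'=u+v(u)$ be the transport from the network measure $\nu$ to the uniform measure on $\mathcal U$. In this way $\ga$ becomes a function of $u$. Define the strain $\eta_e$ and the cost $I$ by
\[
\eta_e=v_e+n_e\cdot s_e,\qquad
I=\frac{|\ga^+\setminus\ga|}\eps+\sum_{e\text{ deep}}\Phi(\eta_e)+\sum_{e\text{ not deep}}g'_e,
\]
where the sums run over Delaunay edges.

Let $\La'$ be a lattice within $CA\eps$ of the particles in a region of deep edges of size comparable to $r_x$. Its angle differs from the $\Theta_x$ by at most $C\eps A/r_x$, modulo $\pi/3$. In its frame put $\sigma=(Y-\La')/(a\eps)$. Then $|\sigma|\le CA$ and
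\begin{equation}\label{chart}
\frac{X-\La'}{a\eps}=u+v+\sigma+O(\eps A^2),\qquad(v+\sigma)_e=\eta_e+O(\eps\PP A^2r_x^{-2}).
\end{equation}

\begin{prop}\label{weight}
For suitable $r_1$ and $J$,
\[
\log\mathcal W\le P_*|\T|+\PP N-\E I/\PP.
\]
\end{prop}

\begin{proof}
Constants $\PP'$ will not depend on $r_1$ or $J$. Constants $\PP''$ may depend on $r_1$ but not on $J$.

\emph{Step 1: transport.} Computing $|X_{x'}-X_x|^2$ gives $g'_e=g_e+\nabla g_e\cdot v+\beta_e$, with
\[
\beta_e=(n_e+\eps\Delta_eu)\cdot s_e+\frac\eps2|\Delta_ev+s_e|^2+O(b_e).
\]
The error $b_e=A|\Theta_x^{-1}\Theta_{x'}-O_e|$ is at most $C\eps A^2/r_x$. It vanishes unless $i(x)\ne i(x')$, so $\sum b_e\le C\eps A^2N$. In particular
\[
g'_e-g_e=\eta_e+O(\eps A|\Delta_ev+s_e|+b_e).
\]
Apply \eqref{transport} and \eqref{edge}, with $H'=0$ and $V(g'_e)=0$. The terms involving $\eps|\Delta_ev|$ are absorbed by \eqref{coerglob}, as in Corollary~\ref{tangent}. The remainder is at most $\eps\PP A^CN\le N$. Indeed, $\sum|s_e|^2$ and $\sum|v_x|^2/\ell_x^2$ are at most $\PP A^2N$, and the events $W_x$ in \eqref{coerglob} have probability at most $\PP L^{-19}$.

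This leaves a gain of $\E[\sum\Phi(|D_xv|)+\sum\tau_e\Phi(\eta_e)]/\PP'$. Near a deep edge, use \eqref{chart} with $\La'=\La_{i(x)}$. Then $\sigma$ does not depend on $u$, and we apply \eqref{coerloc} to $v+\sigma$. With Theorem~\ref{free} we get
\begin{multline*}
\log|\mathcal U|\le f|G|+\PP'N+\sum_et_e\cdot s_e+\E[U+\nabla U\cdot v]\\
+\sum_x\lambda_x[|v_x|]-\frac1{\PP'}\E\sum_{e\text{ deep}}\Phi(\eta_e).
\end{multline*}

\emph{Step 2: errors.} Sites with $r_x\le r_0$ are recorded, so $|v_x|\le M+1$ there. At the other sites only the mass term matters, by Theorem~\ref{free}. By \eqref{sbound}, the terms with $U$ and $\lambda_x$ are at most $\PP'(N+\E\sum_{\varsigma_i>r_1}d_i)$. The same bound holds for the sum of $(t_e-pn_e)\cdot s_e$ over edges between unrecorded sites. This follows from \eqref{sbound}, Theorem~\ref{free} and the Cauchy--Schwarz inequality on each $D_i$.

A rigid field of size $CA$ differs from a true isometry by $O(\eps A^2)$ in our units. So the minimality of $\La_i$, with \eqref{chart} and Lemma~\ref{korn}, gives
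\[
d_i\le CM+\frac C{\varsigma_i}\sum_{e\subset D_i}|\eta_e|,\qquad\varsigma_i>r_1.
\]
Now choose $r_1$ large. By $\delta t\le\Phi(t)+\delta^2$, the errors so far are at most $\PP'N$ plus half of the gain.

On an edge with a recorded endpoint,
\[
|(t_e-pn_e)\cdot s_e|+|n_e\cdot s_e|\le\PP'(1+g'_e+|u'_x|+|u'_{x'}|).
\]
If the other endpoint is unrecorded, its $|u'|$ is at most $Cr_1^2\sum d_i$, summed over the adjacent indices. For these indices $D_i$ lies in the layer, and $d_i\le C\sum_{e\subset D_i}(1+g'_e)$ by Lemma~\ref{korn}. So these edges contribute at most $\PP''\sum_{\mathcal S}(1+g'_e)$.

\emph{Step 3: area.} There are $2|\ga^+|$ Delaunay triangles. Each has sides at least $1$ and circumradius at most $1$, so its largest angle lies in $[\pi/3,2\pi/3]$. Its area is therefore at least $\sqrt3/4$. The excess is at least $c(|e|-1)$ for each of the two shorter sides $e$, and also for the longest side if the triangle is not obtuse. One of the two angles opposite a Delaunay edge is at most $\pi/2$. So the triangles not in $G$, whose number is at most $CN$, have total excess at least $c\eps\sum_{e\notin G}g'_e$.

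The total area of the triangles of $G$ depends only on the boundary sites, and these are recorded. Up to $C\eps N$ it can be computed from $Y$. A triangle with vertices $Y_x$ has area
\[
\frac{\sqrt3}4a^2\Big(1+\frac23\eps\sum n_e\cdot s_e+O\Big(\eps^2\sum|s_e|^2\Big)\Big),
\]
with sums over its three sides. Adding all areas and using \eqref{tune},
\begin{multline*}
P_*|\T|\ge|G|\big(\log z+2\log(a\eps)+f\big)+p\sum_{e\in G}n_e\cdot s_e\\
+\frac c\eps|\ga^+\setminus\ga|+c\sum_{e\notin G}g'_e-CN-C\sum_{\mathcal S}g'_e.
\end{multline*}
The term $p\sum n_e\cdot s_e$ cancels against the one left from Steps~1 and~2. We obtain
\[
\log\mathcal W\le P_*|\T|+\PP''N+\PP''\,\E\sum_{\mathcal S}g'_e-\E I/\PP''.
\]
On deep edges $(g'_e-4M)_+\le\Phi(\eta_e)$. So \eqref{pigeon} and \eqref{count} give $\sum_{\mathcal S}g'_e\le\PP''N+I/J$. It remains to choose $J$ large.
\end{proof}

\subsection{The cost of defects}

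\begin{lem}\label{cost}
If $A$ is large enough, then $I\ge A(N/\PP-|\T|/L^2)$.
\end{lem}

\begin{proof}
Let $\xi_0=2\cdot10^5r_1J$ and $\bar\xi=\max(\xi,\xi_0)$. Call $y$ a \emph{witness} if $\xi(y)<L$ and $\bar\xi\ge\bar\xi(y)/2$ on the disc $D_y=D(y,10\bar\xi(y))$. Note that $\ga$ is not $(a,A\eps)$-crystalline in $D(y,2\bar\xi(y))$. We show that $D_y$ contributes at least $A/\PP$ to $I$.

Let $\bar\xi(y)\le2\xi_0$. Suppose that $D_y$ contains no point of $\ga^+\setminus\ga$, and that all its gaps are at most $A/\xi_0^3$. Then its triangles are almost equilateral. Adding them one at a time, we find that the particles in $D(y,3\bar\xi(y))$ are within $C\xi_0^2\eps(1+A/\xi_0^3)\le A\eps$ of a lattice, with no site missing. This is a contradiction. So there is an added point or a large gap, and either contributes $A/\PP$.

Let $\bar\xi(y)>2\xi_0$. Then $D_y$ is covered by boundedly many overlapping crystalline discs of radius $\xi(y)/3$. So its particles are within $CA\eps$ of one lattice, and its edges are deep. By \eqref{chart}, Lemma~\ref{korn} and \eqref{young}, the displacement in $D(y,2\xi(y)+1)$ differs from a rigid field by at most
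\[
CM+C\log L+C\sum_{e\subset D_y}\Phi(\eta_e).
\]
This must exceed $A/2$, so the sum is at least $cA$.

Start from any $y$ with $\xi(y)<L$. If it is not a witness, move to a point of $D_y$ where $\bar\xi$ is less than half as large, and repeat. We reach a witness within distance $20\bar\xi(y)$. Select witnesses $y_1,\dots,y_n$ with disjoint discs greedily, going through the dyadic ranges of $\bar\xi$ in increasing order. Then each $y$ with $\xi(y)<L$ is within $50\bar\xi(y)$ of some $y_j$. Therefore
\[
\int_{\xi<L}\bar\xi^{-2}\le C\sum_j\int_{D(y_j,50L)}\frac{dy}{1+|y-y_j|^2}\le Cn\log L.
\]
Finally, $I\ge nA/\PP$, and $N\le\PP\int\bar\xi^{-2}$ by \eqref{count}.
\end{proof}

\noindent{\it Proof of Theorem~\ref{main}.} Combine Proposition~\ref{weight}, Lemma~\ref{cost} and the bound $e^{\PP N}$ on the number of patterns. We can fix $A=\PP$ so large that
\[
\sum_{\text{patterns}}e^N\mathcal W\le\exp\big((P_*+\PP L^{-2})|\T|\big).
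\]
Then fix $q$ so large that all preceding estimates hold and $A\eps\le(\log z)^{-1+\kappa}$. By \eqref{lower} and \eqref{count}, the Gibbs measure $\mu_\T$ on the torus satisfies
\[
\log\mu_\T\Big[\exp\Big(c\int_\T\max(1,\xi)^{-2}\Big)\Big]\le\PP L^{-2}|\T|.
\]
Consider a square whose side is smaller than that of $\T$ by $4$. On it, $\mu$ has density at most $\exp(Cz|\T|^{1/2})$ with respect to $\mu_\T$, because emptying a unit strip along its boundary costs at most such a factor. Also $\xi(y)$ depends only on the configuration in $D(y,L+1)$. Use Jensen's inequality and the translation invariance of $\mu$, and let $|\T|\to\infty$. This gives
\[
\mu\big[\max(1,\xi(0))^{-2}\big]\le\PP L^{-2}\le L^{-1}.
\]
If $\ga$ is not crystalline in $D(0,r)$, then $\xi(0)\le r$. Markov's inequality gives the claim with $c=\alpha/q$. \quad$\square$

\subsection{Correlation length and spectral gap}

Let $\psi_y(\ga)$ be the mean of $e^{6i\vartheta}$ over all pairs of particles in $D(y,2)$ at distance at most $1.1$, where $\vartheta$ is the direction of the pair. Put $\psi_y=0$ if there is no such pair.

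\begin{corollary}
With $\kappa$, $c$ and $a$ as in Theorem~\ref{main}, let $r=\exp(\frac13(\log z)^c)$. For large $z$ and every Gibbs measure $\mu$ the following holds.
\begin{enumerate}
\item $\operatorname{Re}\mu[\psi_0\overline{\psi_y}]\ge1-C(\log z)^{-2+2\kappa}$ for $|y|\le r-3$.
\item The density of $\mu$ is within $C/r$ of $2/(\sqrt3a^2)$. In particular, a jump of the density at $z$ has size at most $C/r$.
\item The spectral gap of the Glauber dynamics is at most $C/r$.
\end{enumerate}
\end{corollary}

\begin{proof}
The configuration is crystalline in $D(0,r)$ with probability at least $1-1/r$. The first two statements follow directly. For the third, fix a smooth non-zero $\chi\ge0$ supported in the unit disc. For $|k|=4\pi/(\sqrt3a)$ put
\[
F_k(\ga)=r^{-2}\sum_{x\in\ga}\chi(x/r)e^{ik\cdot x}.
\]
Then $\mathcal E(F_k,F_k)\le C/r^2$, and $|\mu[F_k]|\le C/r$ by translation invariance. If $\ga$ is crystalline in $D(0,r)$, then $|F_k|\ge1/C$ whenever $k$ is within $1/(Cr)$ of a reciprocal lattice vector. Averaging over the direction of $k$, we find one with $\Var_\mu F_k\ge1/(Cr)$. Take its real or imaginary part.
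\end{proof}

A rotation invariant measure has $\mu[\psi_y]=0$. So at each large activity, either some Gibbs measure breaks the rotational symmetry, or the truncated orientational correlations stay close to one up to distance $r$.

\end{document}
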